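\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\X}{\mathbb X}
\newcommand{\x}{\mathbf x}
\newcommand{\be}{\mathbf e}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Wc}{\mathcal W}
\newcommand{\hh}{\mathfrak h}
\renewcommand{\d}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\allowdisplaybreaks

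\begin{document}
\title{Global well-posedness does not imply convergence in mean-field games:\\ a smooth counterexample without shocks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This work addresses the limit theory for mean-field games in the absence of monotonicity. We construct a game with smooth data, a strictly convex Hamiltonian and non-degenerate independent noises, which has exactly one mean-field equilibrium from \emph{every initial time and every initial law}. This equilibrium depends continuously on both, so that the value function has no shocks. For each $N$, the $N$-player game also has exactly one closed-loop Nash equilibrium. Nevertheless, for an open set of initial laws, the Nash equilibria stay at a fixed distance from the mean-field equilibrium with probability close to one, and their values fail to converge to the mean-field value. Convergence is restored, at rate $N^{-1/2}$, by an arbitrarily small smooth change of the terminal reward. The proof uses the weak formulation and its backward stochastic differential equations to determine the drift of the population up to an error smaller than $N^{-1/2}$. We then show that fluctuations of that order create a barrier which the mean-field equilibrium crosses and the finite population does not. The argument also applies to open-loop equilibria, and to the vanishing viscosity limit of a quasilinear system.
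\end{abstract}

\setlength{\parindent}{0pt}
\setlength{\parskip}{0.5em}
\tableofcontents

\section{Introduction}

The subject of this paper is the convergence problem for mean-field games. These games were proposed by Lasry and Lions \cite{LL} and by Huang, Malham\'e and Caines \cite{HMC} to describe symmetric stochastic differential games with many players. The description is justified when the Nash equilibria of the $N$-player game approach an equilibrium of the limit model. We refer to Carmona and Delarue \cite{CD} for a general account.

A first family of results on this problem relies on compactness. Lacker \cite{La16} and Fischer \cite{Fi} treated open-loop equilibria. Closed-loop equilibria were treated by Lacker \cite{La20}, and then by Lacker and Le Flem \cite{LLF} and Djete \cite{Dj}. Under mild assumptions, every limit point of Nash equilibria is a \emph{weak} mean-field equilibrium, in which the flow of measures is allowed to be random. Convergence follows when the weak equilibrium is unique, as it is under the Lasry--Lions monotonicity condition. Weak equilibria need not be mixtures of ordinary ones, however. In the example of \cite[Section 3]{La16}, the population tosses a coin at an intermediate time, from which the game has several equilibria.

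A second family of results gives rates. Cardaliaguet, Delarue, Lasry and Lions \cite{CDLL} proved convergence whenever the master equation has a sufficiently smooth solution. Their method was refined by Delarue, Lacker and Ramanan \cite{DLR}, and adapted to Lipschitz-continuous solutions of monotone games by Mou and Zhang \cite{MZ}. Other quantitative results use various forms of monotonicity, dissipativity or smallness, see Lauri\`ere and Tangpi \cite{LT}, Jackson and Tangpi \cite{JT}, and Cirant and Redaelli \cite{CR}. Our starting point is the work of Possama\"i and Tangpi \cite{PT}. In the weak formulation of Carmona and Lacker \cite{CL}, they describe the finite-player and the mean-field game by backward stochastic differential equations (BSDEs). They obtain rates without monotonicity and without the master equation, assuming in particular that the mean-field equilibrium is unique and that the drift is strongly dissipative.

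This raises the question of whether such structural conditions are needed for anything more than uniqueness. Uniqueness for one initial law is a fairly weak property, because the population may still visit states from which there are several equilibria, and the value function may have shocks. The natural hypothesis is that the mean-field game is \emph{globally well-posed}: from every initial time and every initial law it has exactly one equilibrium, which depends continuously on them.

\begin{center}
\emph{Must the Nash equilibria of a smooth, globally well-posed game converge to its mean-field equilibrium?}
\end{center}

There are good reasons to expect so. In such a game there is never a choice between equilibria on which a coin could be tossed. Moreover, in the models solved by Delarue and Foguen Tchuendom \cite{DFT} and by Cecchin, Dai Pra, Fischer and Pelino \cite{CDFP}, the finite population acts as a small viscosity in a scalar conservation law. For such equations, a continuous solution is always the vanishing viscosity limit.

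We prove that the answer is negative. In our game, the players forecast the first two moments of a function $\xi$ of the terminal position of the population. Their actions therefore respond to the conditional variance of $\xi$. This variance is zero in every mean-field equilibrium, so the way in which it enters the Hamiltonian has no bearing on well-posedness. The proof then has three steps:
\begin{itemize}
\item[$(i)$] we use the BSDEs of the $N$-player game to reduce the motion of one empirical mean to a scalar forward--backward equation, with noise of size $N^{-1/2}$ and an error of smaller order;
\item[$(ii)$] we show that, within distance of order $N^{-1/2}$ from the origin, the conditional variance is large enough to switch off the drift which carries this mean towards the origin;
\item[$(iii)$] we deduce that the finite population is unlikely to cross this thin layer, whereas the mean-field equilibrium passes through it.
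\end{itemize}
The accuracy in $(i)$ is essential. A mean-field equilibrium generates approximate Nash equilibria which converge to it, so the result cannot follow from an argument that tolerates arbitrary errors of size $o(1)$.

Our result compares with earlier work as follows.
\begin{itemize}
\item[$(i)$] The selection theorems of \cite{CDFP,DFT}, of Cecchin and Dianetti \cite{CDi}, and of Daudin, Jackson and Seeger \cite{DJS} decide which of several mean-field equilibria is the limit. Here there is a single candidate at every time and in every state, and it is not the limit.
\item[$(ii)$] Other failures of the mean-field approximation were found by Campi and Fischer \cite{CF}, with absorption and degenerate noise, and by Cardaliaguet and Rainer \cite{CRa}, with an infinite horizon and punishment strategies. Our game has a finite horizon and non-degenerate noise, and its only Nash equilibrium is the Markovian one given by the Nash system.
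\item[$(iii)$] Uniqueness of weak equilibria in \cite{La16,LLF} cannot be replaced by uniqueness of ordinary equilibria, even for all initial conditions. Likewise, the regularity of the value function used in \cite{CDLL,MZ} cannot be replaced by continuity in the class of games considered here.
\end{itemize}

Several ingredients are borrowed. The BSDE characterisation of Nash equilibria goes back at least to Hamad\`ene, Lepeltier and Peng \cite{HLP}, and we use it in the form of \cite[Proposition 2.6]{PT}. The idea that only a few players can be influential at once is due to Lacker \cite{La20}, and Lemma \ref{lem:influence} is a quantitative version of it for our game. The reduction of a game to a forward--backward equation for its mean, with noise $N^{-1/2}$, appears in \cite{DFT}. Our barriers are viscous travelling waves, a classical tool for conservation laws, and we combine them with the exponential transform used for quadratic BSDEs \cite{Ko}.

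The example has limitations. The rewards grow linearly in the state, the Hamiltonian is not quadratic, and the data are $C^\infty$ but not analytic. We do not know whether the same phenomenon occurs on the torus, with a quadratic Hamiltonian, or with analytic data. It is also not stable under perturbation of the data, as Theorem \ref{thm:perturb} shows.

Section \ref{sec:setting} describes the games and states the results. Section \ref{sec:wp} constructs the example and proves that both the $N$-player game and the mean-field game are well-posed. Section \ref{sec:limit} starts with a case study and then treats the large population limit. It relies on three estimates for the reduced equation, which are proved in Section \ref{sec:estimates}.

{\footnotesize
\textbf{Notations:} The canonical basis of $\R^4$ is $(\be_1,\dots,\be_4)$, and the coordinates of $x\in\R^4$ are $x_1,\dots,x_4$. Upper indices refer to players. We let $\Pc_1$ be the set of probability measures on $\R^4$ with a finite first moment, endowed with the Wasserstein distance $\Wc_1$, and we write $\overline m$ for the mean of $m\in\Pc_1$. For a family indexed by the players, a bar denotes the average, so that $\overline{|\delta|}=\frac1N\sum_{i=1}^N|\delta^i|$. For $\x=(x^1,\dots,x^N)\in(\R^4)^N$, $|\x|$ is the Euclidean norm, and
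\[
L^N(\x)\coloneqq\frac1N\sum_{i=1}^N\delta_{x^i},\qquad \|\x\|\coloneqq\bigg(\frac1N\sum_{i=1}^N|x^i|^3\bigg)^{1/3}.
\]
The gradient with respect to $x^j$ is $D_j$. Controls which agree $\d t\otimes\d\P$--a.e. are identified.\par}

\section{Games in weak formulation: setting and main results}\label{sec:setting}

\subsection{Probabilistic setting}

The horizon is $T\coloneqq2$, and each player has a state in $\R^4$. A game is specified by a Hamiltonian $H:\R^4\longrightarrow\R$ and a map $g:\R\longrightarrow\R^4$. The set of actions $A$ is the closure of $\nabla H(\R^4)$. The cost of an action is $L(a)\coloneqq\sup_{p}\{a\cdot p-H(p)\}$, and we set
\[
\ell(p)\coloneqq p\cdot\nabla H(p)-H(p)=L(\nabla H(p)).
\]

\begin{assumption}\label{ass:data}
$(i)$ The function $H$ is $C^\infty$, its Hessian is everywhere positive definite, and its derivatives of every order $k\ge1$ are bounded. The function $\ell$ is bounded and Lipschitz-continuous, and $L$ is continuous on $A$.

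$(ii)$ The map $g$ is $C^\infty$, and is bounded together with all its derivatives.
\end{assumption}

In particular $A$ is compact and convex, and $\nabla H(p)$ is the only maximiser of $a\cdot p-L(a)$ over $A$. The running and terminal rewards are
\[
F(x,m)\coloneqq x_1-\overline m_1,\qquad G(x,m)\coloneqq(x-\overline m)\cdot g(\overline m_4),\qquad (x,m)\in\R^4\times\Pc_1 .
\]

\subsection{The finite-player game}

Fix $t\in[0,T]$ and $\x\in(\R^4)^N$. Let $\X=(X^1,\dots,X^N)$ be a Brownian motion started from $\x$ at time $t$, with completed natural filtration $(\mathcal F_r)_{r\in[t,T]}$. A strategy is an $A$-valued predictable process. It may thus depend on the past of all the states. For a profile $\alpha=(\alpha^1,\dots,\alpha^N)$, Girsanov's theorem gives an equivalent probability measure $\P^\alpha$ under which
\[
\d X^i_r=\alpha^i_r\,\d r+\d W^{\alpha,i}_r,\qquad i\in\{1,\dots,N\},
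\]
with independent Brownian motions $W^{\alpha,i}$. Player $i$ maximises
\[
J^i(\alpha)\coloneqq\E^{\P^\alpha}\bigg[\int_t^T\big(F(X^i_r,L^N(\X_r))-L(\alpha^i_r)\big)\d r+G\big(X^i_T,L^N(\X_T)\big)\bigg].
\]

\begin{definition}
A profile $\alpha$ is a $($closed-loop$)$ Nash equilibrium if $J^i(\alpha)\ge J^i(\beta,\alpha^{-i})$ for every $i$ and every strategy $\beta$.
\end{definition}

The associated Nash system is
\begin{equation}\label{eq:nash}
\begin{cases}
\displaystyle\partial_tu^{i}+\frac12\Delta u^{i}+H(D_iu^{i})+\sum_{j\ne i}\nabla H(D_ju^{j})\cdot D_ju^{i}+F(x^i,L^N(\x))=0,\\
u^{i}(T,\x)=G(x^i,L^N(\x)).
\end{cases}
\end{equation}

\begin{proposition}\label{prop:nash}
Let Assumption \ref{ass:data} hold. The system \eqref{eq:nash} has a unique classical solution $u=(u^{i,N})_{i\le N}$ such that $u$ and $Du$ are continuous up to time $T$ and grow at most linearly in $\x$. For every $(t,\x)$, the game has exactly one Nash equilibrium. It is given by $\hat\alpha^i_r=\nabla H(D_iu^{i,N}(r,\X_r))$, and $J^i(\hat\alpha)=u^{i,N}(t,\x)$.
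\end{proposition}

We write $\P^N_\x$ for the measure $\P^{\hat\alpha}$ when the game starts from $(0,\x)$.

\subsection{The mean-field game}

Fix $(t,m)\in[0,T]\times\Pc_1$. A single player now has initial law $m$ at time $t$, and dynamics $\d X_r=\alpha_r\d r+\d W^\alpha_r$ under $\P^\alpha$. Given a continuous flow $\mu:[t,T]\longrightarrow\Pc_1$, this player maximises
\[
\E^{\P^\alpha}\bigg[\int_t^T\big(F(X_r,\mu_r)-L(\alpha_r)\big)\d r+G(X_T,\mu_T)\bigg].
\]

\begin{definition}
A mean-field equilibrium from $(t,m)$ is a pair $(\alpha,\mu)$ such that $\alpha$ is optimal against $\mu$, and $\mu_r=\P^\alpha\circ X_r^{-1}$ for all $r\in[t,T]$. The mean-field game is \emph{globally well-posed} if it has exactly one equilibrium $(\alpha^{t,m},\mu^{t,m})$ from every $(t,m)\in[0,T]\times\Pc_1$, and $(t,m,r)\longmapsto\mu^{t,m}_r$ is continuous.
\end{definition}

In that case we let $U(t,x,m)$ be the optimal reward against $\mu^{t,m}$ of a player who starts from $x$ at time $t$. This is the function which the master equation describes.

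\subsection{Main results}

\subsubsection{Failure of convergence}

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1/12]$, there are data $(H,g)$ satisfying Assumption \ref{ass:data}, and constants $x_o>0$ and $c_o>0$, with the following properties.

$(i)$ The mean-field game is globally well-posed. Its value $U$ is a continuous function of $(t,x,\overline m)$, of class $C^\infty$ outside the set $\{t\le1,\ \overline m_4=0\}$.

$(ii)$ Let $m\in\Pc_1$ satisfy $0<\overline m_4<x_o$. Let $\x^N\in(\R^4)^N$ be such that $L^N(\x^N)\longrightarrow m$ weakly and $\sup_N\|\x^N\|<\infty$. Then
\begin{equation}\label{eq:main}
\int_{\R^4}x_4\,\mu^{0,m}_1(\d x)\le-c_o,\qquad\text{whereas}\qquad
\liminf_{N\to\infty}\P^N_{\x^N}\Big[\overline X_r\cdot\be_4>0\text{ for all }r\in[0,1]\Big]\ge1-\eps .
\end{equation}
In particular,
\[
\liminf_{N\to\infty}\P^N_{\x^N}\Big[\Wc_1\big(L^N(\X_1),\mu^{0,m}_1\big)\ge c_o\Big]\ge1-\eps .
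\]

$(iii)$ If in addition $m$ is not supported by an affine hyperplane, then
\[
\liminf_{N\to\infty}\frac1N\sum_{i=1}^N\big|u^{i,N}(0,\x^N)-U\big(0,x^{i,N},L^N(\x^N)\big)\big|>0 .
\]
\end{theorem}

The conditions on $\x^N$ hold almost surely for independent samples from a law $m$ with a finite third moment. Note also that $U$ is smooth near the initial conditions in $(ii)$.

\begin{remark}
The limit theorem of Lacker and Le Flem {\rm\cite{LLF}} covers our game, with the exponents $p=1$ and $p'=3$ in their assumptions. It states that the flows $(L^N(\X_r))_{r\in[0,T]}$ are tight in $C([0,T];\Pc_1)$, and that every limit in law is a weak mean-field equilibrium. By \eqref{eq:main}, each of these limits gives probability at most $\eps$ to the only ordinary equilibrium.
\end{remark}

\subsubsection{Convergence for nearby games}

The next result shows that the example lies on the boundary of a class of games for which the usual theory holds.

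\begin{theorem}\label{thm:perturb}
Let $(H,g)$ be the data constructed for Theorem \ref{thm:main}. There are maps $(g^\theta)_{\theta>0}$, converging to $g$ uniformly with all their derivatives as $\theta\downarrow0$, such that the following holds. For each $\theta>0$, the data $(H,g^\theta)$ satisfy Assumption \ref{ass:data} and define a globally well-posed game. For every $M>0$, this game satisfies
\[
\frac1N\sum_{i=1}^N\bigg(\big|u^{i,N}(0,\x)-U(0,x^i,L^N(\x))\big|+\E^{\P^N_\x}\bigg[\int_0^T\big|\hat\alpha^i_r-\alpha^{0,L^N(\x)}_r\big|\d r\bigg]\bigg)\le\frac{C_{\theta,M}}{\sqrt N},
\]
for all $N$ and all $\x$ with $\|\x\|\le M$, where the mean-field control is deterministic.
\end{theorem}

\subsection{Two further consequences}

\subsubsection{PDE interpretation}

The reduced equation behind Theorem \ref{thm:main} is a quasilinear system in one space dimension,
\begin{equation}\label{eq:system}
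\partial_tw+a(t,w)\partial_xw+\frac{\sigma^2}2\partial_{xx}w=0\ \text{ on }[0,T)\times\R,\qquad w(T,\cdot)=w_T,
\end{equation}
where $w$ takes values in $\R^2$ and $a$ is scalar.

\begin{corollary}\label{cor:pde}
There are smooth bounded functions $a$ and $w_T$, with bounded derivatives, such that for $\sigma=0$ exactly one characteristic of \eqref{eq:system} passes through each point of $[0,T]\times\R$, and these characteristics define a continuous solution $w^0$. Yet the classical solutions $w^\sigma$ satisfy $\liminf_{\sigma\downarrow0}|w^\sigma(0,x)-w^0(0,x)|\ge1/4$ for all $x\in(0,x_o)$.
\end{corollary}

\subsubsection{The case of open-loop controls}

In the open-loop game the Brownian motions $W^i$ are fixed, strategies are predictable for their joint filtration, and $X^i_r=x^i+\int_0^r\alpha^i_s\d s+W^i_r$. The rewards are unchanged.

\begin{corollary}\label{cor:open}
Theorem {\rm\ref{thm:main}}.$(ii)$ also holds along any sequence of open-loop Nash equilibria.
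\end{corollary}

We do not address the existence of open-loop equilibria.

\section{Existence and uniqueness of equilibria}\label{sec:wp}

\subsection{Nash equilibria and their BSDEs}

The arguments of this subsection are standard. We include them because the rewards are unbounded. Here $N$ is fixed, and constants may depend on it.

\begin{proof}[Proof of Proposition \ref{prop:nash}]
\emph{Step 1: characterisation.} Given a profile $\alpha$, let $Y^i_r$ be the conditional expectation under $\P^\alpha$ of the reward collected by player $i$ after time $r$. The martingale representation property is preserved by Girsanov's transformation \cite[Theorem III.5.24]{JS}. Hence
\begin{equation}\label{eq:bsde}
\d Y^i_r=\big(L(\alpha^i_r)-F(X^i_r,L^N(\X_r))\big)\d r+\sum_{j=1}^NZ^{i,j}_r\cdot\d W^{\alpha,j}_r,\qquad Y^i_T=G(X^i_T,L^N(\X_T)).
\end{equation}
The rewards and all the Girsanov densities have moments of every order. For any strategy $\beta$ we therefore have
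\[
J^i(\beta,\alpha^{-i})-J^i(\alpha)=\E^{\P^{(\beta,\alpha^{-i})}}\bigg[\int_t^T\Big(\beta_r\cdot Z^{i,i}_r-L(\beta_r)-\alpha^i_r\cdot Z^{i,i}_r+L(\alpha^i_r)\Big)\d r\bigg].
\]
Consequently $\alpha$ is a Nash equilibrium if and only if $\alpha^i=\nabla H(Z^{i,i})$ for all $i$.

\emph{Step 2: existence.} Write \eqref{eq:nash} as $\partial_tu+\frac12\Delta u+\mathcal H(\x,Du)=0$. The function $\mathcal H$ is smooth, with $|\mathcal H(\x,q)|\le C(1+|\x|+|q|)$, and the terminal condition and its gradient grow at most linearly. Consider the convex set of continuous functions $q$ with $|q(r,\x)|\le\lambda'\e^{\lambda(T-r)}(1+|\x|)$. For such a $q$, define $u$ by Duhamel's formula with source $\mathcal H(\x,q)$. The gradient bound for the heat kernel gives
\[
|Du(r,\x)|\le C(1+|\x|)\big(1+\lambda'\lambda^{-1/2}\e^{\lambda(T-r)}\big).
\]
For $\lambda$ and $\lambda'$ large, $q\longmapsto Du$ thus maps the set into itself. This map is continuous for locally uniform convergence, and its image is locally bounded in a H\"older space. It has a fixed point by the Schauder--Tychonoff theorem. The corresponding $u$ is a classical solution by the interior Schauder estimates. It\^o's formula and Step 1 show that $\hat\alpha$ is a Nash equilibrium, with $Y^i_r=u^i(r,\X_r)$ and $Z^{i,j}_r=D_ju^i(r,\X_r)$.

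\emph{Step 3: uniqueness.} Let $u$ be any solution in the stated class, and let $\alpha$ be any Nash equilibrium, with $(Y,Z)$ as in \eqref{eq:bsde}. Put $\delta Y\coloneqq Y-u(\cdot,\X)$ and $\delta Z\coloneqq Z-Du(\cdot,\X)$. Under $\P^\alpha$, the drift of $\delta Y^i$ is
\[
\ell(Z^{i,i})-\ell(D_iu^i)-\sum_{j=1}^N\big(\nabla H(Z^{j,j})-\nabla H(D_ju^j)\big)\cdot D_ju^i,
\]
and its absolute value is at most $C(1+|\X|)|\delta Z|$. For $C'$ large and any $t_0\in[t,T]$, the process
\[
|\delta Y_r|^2\exp\bigg(C'\int_{t_0}^r(1+|\X_s|)^2\d s\bigg),\qquad r\ge t_0,
\]
is therefore a local sub-martingale. The variable $\sup_r|\X_r|$ has Gaussian tails. Hence this process is a true sub-martingale on $[t_0,(t_0+h)\wedge T]$, for some $h>0$ independent of $t_0$. Since $\delta Y_T=0$, backward induction over intervals of length $h$ gives $\delta Y=0$, and then $\delta Z=0$. This proves both uniqueness statements.
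\end{proof}

Let $c_1,\dots,c_N$ be real numbers with zero sum, and suppose that $g\cdot\be_4=0$. The rewards do not change when each $x^j$ is replaced by $x^j+c_j\be_4$. By uniqueness, neither does $u$. At equilibrium we thus have
\begin{equation}\label{eq:symmetry}
Z^{i,j}\cdot\be_4=Z^{i,i}\cdot\be_4,\qquad (i,j)\in\{1,\dots,N\}^2 .
\end{equation}

\subsection{Construction of the game}\label{sec:construction}

Let $\phi(s)\coloneqq\e^{-1/s}$ for $s>0$ and $\phi(s)\coloneqq0$ for $s\le0$. Its primitive $\Psi(s)\coloneqq\int_0^s\phi(r)\d r$ is convex and non-negative. We will use repeatedly that
\begin{equation}\label{eq:flat}
0\le\phi'\le C_a\,\phi^{a},\qquad\text{for every }a\in(0,1).
\end{equation}
Put $K\coloneqq5/\eps$, and let $\mathcal N$ be the standard normal distribution function. Fix $\Lambda>0$ so large that
\begin{equation}\label{eq:Lambda}
\phi(2h/\Lambda)\le h^2\,\mathcal N\big(-(K+5)/\sqrt h\big),\qquad h\in(0,1].
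\end{equation}
This is possible because the logarithm of the right-hand side is at least $-C/h$. We define
\[
\omega(s,v)\coloneqq\phi\big(\phi(s/\Lambda)-v\big),\qquad\Omega(s)\coloneqq\int_0^s\omega(r,0)\d r .
\]
For $v\ge0$ we have $0\le\omega(s,v)\le\omega(s,0)\le1$, and $\omega(s,0)>0$ if and only if $s>0$. Finally, for $p\in\R^4$ let
\[
\psi(p)\coloneqq-\phi(7-p_1-p_2)-\omega\big(p_1+p_2-7,\;p_3-p_2^2\big),
\]
so that
\begin{equation}\label{eq:psi}
\psi(7-t,\,y,\,y^2+v,\,0)=-\phi(t-y)-\omega(y-t,v).
\end{equation}
The first coordinate of $p$ will serve as a clock. The second and third will be the first two moments of a forecast, with mean $y$ and variance $v$.

\begin{lemma}\label{lem:H}
There are a constant $c_1>0$ and a function $H$ satisfying Assumption {\rm\ref{ass:data}}.$(i)$ such that, on a neighbourhood of $\mathcal K\coloneqq[5,7]\times[-2,2]\times[0,4]\times\{0\}$,
\begin{equation}\label{eq:H}
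H(p)=\frac{p_1^2}2+\frac{p_2^2+p_3^2}{2p_1}+\psi(p)p_4+\frac{c_1}2p_4^2 .
\end{equation}
In particular, for $p\in\mathcal K$,
\begin{equation}\label{eq:Hprop}
\partial_4H(p)=\psi(p),\qquad\nabla\partial_4H(p)=\nabla\psi(p)+c_1\be_4,\qquad\ell(p)=\frac{p_1^2}2 .
\end{equation}
\end{lemma}

\begin{proof}
Denote the right-hand side of \eqref{eq:H} by $H_o$, and let $p_o\coloneqq(6,0,2,0)$. The sum of its first two terms has a positive definite Hessian in $(p_1,p_2,p_3)$ when $p_1>0$. For $c_1$ large, $D^2H_o$ is therefore positive definite on $\{|p-p_o|\le4,\ p_4=0\}$. Define a norm by
\[
|p|_o^2\coloneqq(p_1^2+p_2^2+p_3^2)/16+p_4^2/\delta_o^2 .
\]
For $\delta_o>0$ small, $D^2H_o$ is positive definite near the ellipsoid $\mathcal E\coloneqq\{|p-p_o|_o\le1\}$. This ellipsoid contains $\mathcal K$ in its interior. Take a smooth function $\chi$, compactly supported in $\{p_1>1\}$ and equal to $1$ near $\mathcal E$. Let $j(s)\coloneqq\int_0^{s^+}\e^{-1/r^2}\d r$, and set
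\[
H(p)\coloneqq\chi(p)H_o(p)+c_2\,j\big(|p-p_o|_o-1\big).
\]
The second term vanishes on $\mathcal E$ and has a positive definite Hessian outside $\mathcal E$. By compactness of the support of $\chi$, $D^2H$ is positive definite everywhere once $c_2$ is large. All derivatives of $H$ of positive order are bounded.

For $n\coloneqq|p-p_o|_o$ large, we have $\ell(p)=p_o\cdot\nabla H(p)+c_2\big(nj'(n-1)-j(n-1)\big)$. The derivative in $n$ of the last bracket is $nj''(n-1)=O(n^{-2})$. Thus $\ell$ is bounded and Lipschitz-continuous, and $\ell\circ(\nabla H)^{-1}$ extends continuously to $A$. This extension is $L$, since $L$ is convex and lower semi-continuous. The last identity in \eqref{eq:Hprop} holds because $(p_2^2+p_3^2)/(2p_1)$ is homogeneous of degree one.
\end{proof}

We turn to the terminal reward. Let $I\coloneqq(-2,2)$. Fix a smooth odd function $R:I\longrightarrow\R$ which vanishes on $[-1,1]$, with $R''>0$ on $(1,2)$ and $R''(y)=(2-y)^{-2}$ for $y$ close to $2$. Then $R$ is non-decreasing and onto, $|R|$ is convex, and
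\begin{equation}\label{eq:R}
|R''|\le C(1+R')^2 .
\end{equation}
For $(t,y)\in[0,T]\times I$, define
\begin{equation}\label{eq:Phi}
\Phi^-(t,y)\coloneqq R(y)-\Psi(t-y),\qquad\Phi(t,y)\coloneqq\Phi^-(t,y)+\Omega(y-t).
\end{equation}
These two functions agree when $y\le t$, and in particular at time $T$. We have
\begin{equation}\label{eq:Phider}
\partial_t\Phi(t,y)=\psi(7-t,y,y^2,0),\qquad\partial_y\Phi(t,y)=R'(y)+\phi(t-y)+\omega(y-t,0).
\end{equation}
Hence $\partial_y\Phi>0$, except when $y=t\in[0,1]$, where $\Phi=0$. Each map $\Phi(t,\cdot)$ is thus an increasing homeomorphism from $I$ onto $\R$. We denote its inverse by $\Xi(t,\cdot)$. The function $\Xi$ is continuous, and it is $C^\infty$ outside $[0,1]\times\{0\}$. We choose
\[
\gamma\coloneqq\Xi(T,\cdot),\qquad g\coloneqq(5,\gamma,\gamma^2,0).
\]
Under the substitution $y=\pm(2-\e^{-z})$ with $z$ large, $\Phi(T,y)$ equals $\pm z$ plus a smooth function of $\e^{-z}$. It follows that all derivatives of $\gamma$ are bounded, so that Assumption \ref{ass:data} holds.

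\subsection{Well-posedness of the mean-field game}

\begin{proof}[Proof of Theorem \ref{thm:main}.$(i)$]
Fix $(t,m)$ and a flow $\mu$. Let $y\coloneqq\gamma(\overline\mu_T\cdot\be_4)$ and $p_r\coloneqq(7-r,y,y^2,0)\in\mathcal K$. The rewards are affine in $x$. Up to a term which does not depend on $\alpha$, the criterion is therefore $\E^{\P^\alpha}[\int_t^T(\alpha_r\cdot p_r-L(\alpha_r))\d r]$. Its only maximiser is $\alpha_r=\nabla H(p_r)$.

By \eqref{eq:Hprop} and \eqref{eq:Phider}, the mean of the fourth coordinate under this control is $\overline m_4+\Phi(r,y)-\Phi(t,y)$ at time $r$. The resulting flow is an equilibrium if and only if this mean equals $\Phi(T,y)$ at time $T$, that is, if and only if $\Phi(t,y)=\overline m_4$. There is thus exactly one equilibrium, given by $y=\Xi(t,\overline m_4)$. Its marginal at time $r$ is the convolution of $m$ with the Gaussian law of mean $\int_t^r\nabla H(p_s)\d s$ and covariance $(r-t)\mathrm{Id}$, which is continuous in $(t,m,r)$. Finally, \eqref{eq:Hprop} gives
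\begin{equation}\label{eq:U}
U(t,x,m)=(x-\overline m)\cdot p_t-\int_t^T\ell(p_r)\d r=(x-\overline m)\cdot(7-t,y,y^2,0)-\frac12\int_t^T(7-r)^2\d r .
\end{equation}
The regularity of $U$ follows from that of $\Xi$.
\end{proof}

We set $x_o\coloneqq\Omega(1/2)$ and $c_o\coloneqq\Psi(1/2)$. If $0<\overline m_4<x_o$, then $y=\Xi(0,\overline m_4)$ belongs to $(0,1/2)$. The mean of the fourth coordinate at time $1$ is then $\Phi(1,y)=-\Psi(1-y)\le-c_o$. This proves the first inequality in \eqref{eq:main}.

\section{The large population limit}\label{sec:limit}

\subsection{A case study}

This subsection explains the mechanism and is not used in the proofs. Let $S$ be the mean of the fourth coordinate of the population, and let $\xi\coloneqq\gamma(S_T)$. Suppose that the players assign to $\xi$ a conditional mean $y_r$ and a conditional variance $v_r$. By \eqref{eq:psi}, an infinite population then moves according to
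\[
\dot S_r=-\phi(r-y_r)-\omega(y_r-r,v_r).
\]
In a mean-field equilibrium with $\xi\in(0,1)$, we have $v=0$ and $S_r=\Phi(r,\xi)$. The term $\omega$ brings $S$ down to the origin, which it reaches at time $\xi$ with zero speed. The term $\phi$ then carries it away. Thus $\xi$ is the time at which the population leaves the origin.

Now start from $S_0=0$, and let $\xi$ be uniform on $[0,1]$ and revealed only at time $\xi$. Before that time, $y_r-r=(1-r)/2$ and $v_r=(1-r)^2/12$, so that $\omega$ vanishes by \eqref{eq:Lambda}. The population waits at the origin and leaves at time $\xi$. We find $S_T=-\Psi(T-\xi)$, hence $\gamma(S_T)=\xi$, and the forecast is confirmed. Uncertainty about the departure time therefore sustains itself, although the deterministic game has a single equilibrium from every state.

This shows that waiting is possible. The substance of Theorem \ref{thm:main} is that a finite population is forced to wait. When $S$ is within $K/\sqrt N$ of the origin, the noise has a chance of pushing it far enough down to trigger an early departure, and this chance does not vanish with $N$. The resulting variance switches off $\omega$ throughout the layer. Only the noise can then carry the population across, which is unlikely for $K$ large.

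\subsection{Proof of Theorem \ref{thm:main}}

The game now starts from $(0,\x)$. We write $\P$, $\E$ and $W^j$ for the measure, expectation and Brownian motions at equilibrium, and $\E_\tau$, $\P_\tau$ for conditioning on $\mathcal F_\tau$. Let $(Y,Z)$ be as in \eqref{eq:bsde}, and put
\[
\sigma\coloneqq N^{-1/2},\qquad\widetilde X^i\coloneqq X^i-\overline X,\qquad S\coloneqq\overline X\cdot\be_4,\qquad B\coloneqq\sigma\sum_{j=1}^NW^j\cdot\be_4 .
\]
The process $B$ is a real Brownian motion. We also define
\[
\xi\coloneqq\gamma(S_T),\qquad y_r\coloneqq\E_r[\xi],\qquad v_r\coloneqq\E_r[\xi^2]-y_r^2,\qquad P_r\coloneqq(7-r,\,y_r,\,y_r^2+v_r,\,0)\in\mathcal K .
\]
A player with no influence on the population would use the control $\nabla H(P)$. We measure the influence of player $i$ by
\[
\delta^i\coloneqq Z^{i,i}-P,\qquad\text{so that}\qquad\hat\alpha^i=\nabla H(P+\delta^i).
\]

\begin{convention}\label{conv}
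A statement made at a stopping time $\tau$ means the following. For every $M>0$ there are $C$ and $N_o$, depending only on $M$ and the data, such that for all $N\ge N_o$, all $\x$, and all stopping times $\tau\le T$, the statement holds almost surely on $\{\|\X_\tau\|\le M\}$.
\end{convention}

We will need to localise. The drifts are bounded, so
\[
\sup_{r\in[\tau,T]}\|\X_r\|\le\|\X_\tau\|+C+\sup_{r\in[\tau,T]}\big\|(W^j_r-W^j_\tau)_{j\le N}\big\|.
\]
The last supremum has a bounded conditional third moment. Since $\|\x\|\le N^{-1/3}|\x|$, it is conditionally a supremum of centred Gaussian variables with variance at most $TN^{-2/3}$. By the Borell--TIS inequality \cite[Theorem 2.1.1]{AT}, it exceeds its mean by $1$ with probability at most $\exp(-N^{2/3}/(2T))$. Given $M$, we can therefore choose $M'>M$ such that
\begin{equation}\label{eq:exit}
\bar\tau\coloneqq T\wedge\inf\{r\ge\tau:\|\X_r\|\ge M'\}\qquad\text{satisfies}\qquad\P_\tau[\bar\tau<T]\le\exp\big(-\sigma^{-4/3}/4\big).
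\end{equation}
Statements already proved can be used on $[\tau,\bar\tau]$, with $M'$ in place of $M$.

\subsubsection{Step 1: the influence of the players}

Let $\hh(x)\coloneqq|x|^2\wedge|x|$.

\begin{lemma}\label{lem:influence}
At every stopping time $\tau$,
\begin{gather}
\E_\tau\bigg[\int_\tau^T\overline{\hh(\delta_r)}\,\d r\bigg]\le C\sigma^{6/5},\label{eq:a}\\
\E_\tau\bigg[\int_\tau^T\overline{|\delta_r|}\,\d r\bigg]\le C\big(\sigma\sqrt{v_\tau}+\sigma^{11/10}\big),\label{eq:b}\\
\E_\tau\bigg[\int_\tau^T\big|\overline\delta_r\cdot\be_4\big|\d r\bigg]\le C\sigma^{8/5},\label{eq:c}\\
\frac1N\sum_{i=1}^N\bigg|Y^i_\tau-\widetilde X^i_\tau\cdot P_\tau+\frac12\int_\tau^T(7-r)^2\d r\bigg|\le C\sigma.\label{eq:d}
\end{gather}
\end{lemma}

\begin{proof}
Unless stated otherwise, integrals run over $[\tau,T]$. We have $P_r=\E_r[g(S_T)]+(T-r)\be_1$, and hence
\begin{equation}\label{eq:zeta}
\d P_r=-\be_1\d r+\sum_{j=1}^N\zeta^j_r\d W^j_r,\qquad\E_\tau\bigg[\int\overline{|\zeta|^2}\,\d r\bigg]\le17\sigma^2v_\tau\le C\sigma^2,
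\end{equation}
for some matrix-valued processes $\zeta^j$. Here we used that the conditional variance of $\xi^2$ is at most $16v_\tau$. Let $\beta^i\coloneqq H(P)+L(\hat\alpha^i)-\hat\alpha^i\cdot P$. This process is bounded, and it equals $H(P)-H(Z^{i,i})+\nabla H(Z^{i,i})\cdot\delta^i$. Therefore
\begin{equation}\label{eq:beta}
0\le\beta^i\le C\big(|\delta^i|^2\wedge1\big)\le C\hh(\delta^i).
\end{equation}
The drift of $\widetilde X^i\cdot P$ is $(\hat\alpha^i-\overline{\hat\alpha})\cdot P-\widetilde X^i\cdot\be_1+\Tr[\zeta^i-\overline\zeta]$. Comparing with \eqref{eq:bsde}, we get $Y^i=\widetilde X^i\cdot P+Q^0+Q^i$, where
\[
Q^0_r\coloneqq-\E_r\bigg[\int_r^T\Big(\ell(P_s)+\big(\overline{\hat\alpha}_s-\nabla H(P_s)\big)\cdot P_s+\Tr[\overline\zeta_s]\Big)\d s\bigg],\qquad
Q^i_r\coloneqq\E_r\bigg[\int_r^T\big(\Tr[\zeta^i_s]-\beta^i_s\big)\d s\bigg].
\]
For $k\in\{0,\dots,N\}$, let $z^{k,j}$ be the integrand of $Q^k$ against $W^j$. Identifying the integrands of $Y^i$ against $W^i$ gives
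\begin{equation}\label{eq:split}
\delta^i=\pi^i+z^{i,i},\qquad\pi^i\coloneqq(\zeta^i)^\top\widetilde X^i+z^{0,i}-\frac PN .
\end{equation}
By \eqref{eq:Hprop}, $\ell(P_s)=(7-s)^2/2$ is deterministic. It\^o's isometry then yields
\begin{equation}\label{eq:z0}
\E_\tau\bigg[\int\sum_{j=1}^N|z^{0,j}|^2\d r\bigg]\le C\,\E_\tau\bigg[\int\overline{|\delta|^2\wedge1}\,\d r\bigg]+C\sigma^2\le C .
\end{equation}

\emph{Proof of \eqref{eq:a}.} By H\"older's inequality, the average of $|\zeta^i|^{6/5}|\widetilde X^i|^{6/5}$ is at most $(\overline{|\zeta|^2})^{3/5}(\overline{|\widetilde X|^3})^{2/5}$. A second application of H\"older's inequality, together with \eqref{eq:zeta} and \eqref{eq:z0}, gives
\begin{equation}\label{eq:pi}
\E_\tau\bigg[\int\overline{|\pi|^{6/5}}\,\d r\bigg]\le C\sigma^{6/5}.
\end{equation}
For $i\ge1$, the process $Q^i$ is bounded by a constant depending only on the data. Let $f(x)\coloneqq\cosh(\lambda x)-1$, so that $f''\ge\lambda^2\vee\lambda|f'|$. The drift of $f(Q^i)$ is at least
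\[
\frac12f''(Q^i)\sum_{j=1}^N|z^{i,j}|^2-C|f'(Q^i)|\Big(|z^{i,i}|^2+|\pi^i|^2\wedge1+|\zeta^i|\Big),
\]
by \eqref{eq:beta} and \eqref{eq:split}. Fix $\lambda$ so large that $C|f'|\le f''/4$. On the range of $Q^i$, $f'$ is bounded and $|f'|^2\le Cf$. By Young's inequality, the drift is then at least
\[
\frac{\lambda^2}4|z^{i,i}|^2-C_ff(Q^i)-C\big(|\pi^i|^{6/5}+|\zeta^i|^2\big)
\]
for some constant $C_f$. Apply It\^o's formula to $\e^{C_fr}f(Q^i_r)$, and use $f\ge0$ and $f(Q^i_T)=0$. This gives
\[
\E_\tau\bigg[\int|z^{i,i}|^2\d r\bigg]\le C\,\E_\tau\bigg[\int\big(|\pi^i|^{6/5}+|\zeta^i|^2\big)\d r\bigg].
\]
Since $\hh(\delta^i)\le4|\pi^i|^{6/5}+4|z^{i,i}|^2$, averaging over $i$ and using \eqref{eq:zeta} and \eqref{eq:pi} proves \eqref{eq:a}.

\emph{Proof of \eqref{eq:b}.} By \eqref{eq:a}, the left-hand side of \eqref{eq:z0} is in fact at most $C\sigma^{6/5}$. The Cauchy--Schwarz inequality and \eqref{eq:zeta} then give
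\[
\E_\tau\bigg[\int\overline{|\pi|}\,\d r\bigg]\le C\big(\sigma\sqrt{v_\tau}+\sigma^{8/5}\big).
\]
For $z^{i,i}$ we use the inequalities of Burkholder--Davis--Gundy and Doob with exponent $12/11$. As $\beta^i$ is bounded,
\begin{align*}
\E_\tau\bigg[\int|z^{i,i}|\d r\bigg]&\le C\,\E_\tau\bigg[\bigg|\int\big(\Tr[\zeta^i]-\beta^i\big)\d r\bigg|^{12/11}\bigg]^{11/12}\\
&\le C\,\E_\tau\bigg[\int|\zeta^i|^2\d r\bigg]^{1/2}+C\,\E_\tau\bigg[\int\beta^i\d r\bigg]^{11/12}.
\end{align*}
By Jensen's inequality, \eqref{eq:zeta}, \eqref{eq:beta} and \eqref{eq:a}, the average of the right-hand side is at most $C(\sigma\sqrt{v_\tau}+\sigma^{11/10})$.

\emph{Proof of \eqref{eq:c}.} The rewards $F$ and $G$ sum to zero over the players, so $\overline Y_r=-\E_r[\int_r^T\overline{\ell(P_s+\delta_s)}\d s]$. By \eqref{eq:symmetry} and $P\cdot\be_4=0$, the integrand of $\overline Y$ against each of the $N$ Brownian motions $W^j\cdot\be_4$ is $\overline\delta\cdot\be_4$. Since $\ell(P)$ is deterministic and $\ell$ is bounded and Lipschitz-continuous, we get
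\[
N\,\E_\tau\bigg[\int|\overline\delta\cdot\be_4|^2\d r\bigg]\le\E_\tau\bigg[\bigg(\int\big(\overline{\ell(P+\delta)}-\ell(P)\big)\d r\bigg)^2\bigg]\le C\,\E_\tau\bigg[\int\overline{\hh(\delta)}\,\d r\bigg]\le C\sigma^{6/5}.
\]
This implies \eqref{eq:c}.

Finally, \eqref{eq:d} follows from the definitions of $Q^0$ and $Q^i$, by \eqref{eq:a}, \eqref{eq:b}, \eqref{eq:zeta} and \eqref{eq:beta}.
\end{proof}

\subsubsection{Step 2: reduction to a scalar equation}

Write $\omega_r\coloneqq\omega(y_r-r,v_r)$.

\begin{lemma}\label{lem:reduced}
We have $\d S_r=b_r\d r+\sigma\d B_r$ and $S_T=\Phi^-(T,y_T)$, where $b$ is bounded and
\begin{equation}\label{eq:drift}
-\phi(r-y_r)-2\omega_r-\rho_r\le b_r\le-\phi(r-y_r)+\rho_r,\qquad\rho_r\coloneqq\phi'(r-y_r)\rho^1_r+\rho^2_r .
\end{equation}
The processes $\rho^1$ and $\rho^2$ are non-negative and satisfy $\rho^1\le C+\rho^2$. At every stopping time $\tau$,
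\begin{equation}\label{eq:rho}
\E_\tau\bigg[\int_\tau^T\rho^1_r\d r\bigg]\le C\big(\sigma\sqrt{v_\tau}+\sigma^{11/10}\big),\qquad\E_\tau\bigg[\int_\tau^T\rho^2_r\d r\bigg]\le C\sigma^{6/5}.
\end{equation}
\end{lemma}

\begin{proof}
The drift $b$ is the average of $\partial_4H(P+\delta^i)$. The second and third derivatives of $H$ are bounded, so Taylor's formula and \eqref{eq:Hprop} give
\[
|b-\psi(P)|\le|\nabla\psi(P)|\,\overline{|\delta|}+c_1|\overline\delta\cdot\be_4|+C\,\overline{\hh(\delta)} .
\]
By \eqref{eq:psi}, $\psi(P_r)=-\phi(r-y_r)-\omega_r$. By \eqref{eq:flat}, $|\nabla\psi(P_r)|\le C\phi'(r-y_r)+C\sqrt{\omega_r}$. Moreover $C\sqrt{\omega_r}|\delta^i|\le\omega_r+C'\hh(\delta^i)$. This follows from Young's inequality if $|\delta^i|\le1$, and from $\omega_r\le1$ otherwise. Thus \eqref{eq:drift} holds with
\[
\rho^1\coloneqq C_H\overline{|\delta|},\qquad\rho^2\coloneqq C_H\big(\overline{\hh(\delta)}+|\overline\delta\cdot\be_4|\big),
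\]
for a constant $C_H$ depending only on $H$. We have $\rho^1\le C_H+\rho^2$ because $|x|\le1+\hh(x)$. The bounds \eqref{eq:rho} follow from Lemma \ref{lem:influence}.
\end{proof}

The next proposition contains what we need to know about this equation. It is proved in Section \ref{sec:estimates}. The numerical constants in $(ii)$ and $(iii)$ do not depend on $K$ or $\Lambda$, which is why these could be fixed beforehand.

\begin{proposition}\label{prop:estimates}
At every stopping time $\tau$,
\begin{itemize}
\item[$(i)$] $\E_\tau\big[\int_\tau^T\rho_r\d r\big]\le C\sigma^{21/20};$
\item[$(ii)$] if $y_\tau\ge\tau$, then $S_\tau\ge-4\sigma;$
\item[$(iii)$] if $\tau\le1$ and $S_\tau\ge0$, then $\Psi(\tau-y_\tau)\le2\sigma$.
\end{itemize}
\end{proposition}

\subsubsection{Step 3: the variance near the origin}

\begin{lemma}\label{lem:variance}
At every stopping time $\tau$, if $\tau\le1$ and $S_\tau\le K\sigma$, then $\omega_\tau\le\sigma^2$.
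\end{lemma}

\begin{proof}
If $y_\tau\le\tau$, then $\omega_\tau=0$. Otherwise, let $h\coloneqq(y_\tau-\tau)/2\in(0,1)$ and $\tau'\coloneqq\tau+h\le T$. By \eqref{eq:drift},
\[
S_{\tau'}\le K\sigma+\sigma(B_{\tau'}-B_\tau)+\int_\tau^T\rho_r\d r .
\]
Consider the event on which $B_{\tau'}-B_\tau<-K-5$, $\int_\tau^T\rho_r\d r\le\sigma$, and $\bar\tau=T$. By Proposition \ref{prop:estimates}.$(i)$, Markov's inequality and \eqref{eq:exit}, its conditional probability is at least $\mathcal N(-(K+5)/\sqrt h)-C\sigma^{1/20}$. On this event $S_{\tau'}<-4\sigma$. Proposition \ref{prop:estimates}.$(ii)$ then gives $y_{\tau'}<\tau'=y_\tau-h$. Using \eqref{eq:Lambda}, we obtain
\[
v_\tau\ge\E_\tau\big[(y_{\tau'}-y_\tau)^2\big]\ge\phi(2h/\Lambda)-C\sigma^{1/20}.
\]
Hence $\omega_\tau\le\phi(C\sigma^{1/20})$, which is smaller than $\sigma^2$ for $N$ large.
\end{proof}

\subsubsection{Step 4: the population does not cross}

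We now prove the second inequality in \eqref{eq:main}. Take $\x=\x^N$. The bound on the third moments implies that $L^N(\x^N)\longrightarrow m$ in $\Pc_1$. Thus $S_0\longrightarrow\overline m_4>0$, and $S_0\ge K\sigma$ for $N$ large. Define $\bar\tau$ by \eqref{eq:exit} from time $0$, and let
\[
\tau_o\coloneqq1\wedge\bar\tau\wedge\inf\{r\ge0:S_r=0\}.
\]
Since $\Psi$ is convex and $y$ is a bounded martingale, It\^o's formula and Proposition \ref{prop:estimates}.$(iii)$ give
\begin{equation}\label{eq:leak}
\E\bigg[\int_0^{\tau_o}\phi(r-y_r)\d r\bigg]\le\E\big[\Psi(\tau_o-y_{\tau_o})\big]\le2\sigma .
\end{equation}
Next apply It\^o's formula to $((K\sigma-S)^+)^2$ on $[0,\tau_o]$, where $(K\sigma-S)^+\le K\sigma$. By the lower bound in \eqref{eq:drift},
\[
K^2\sigma^2\,\P[S_{\tau_o}=0]\le\sigma^2+2K\sigma\,\E\bigg[\int_0^{\tau_o}\mathbf 1_{\{S_r\le K\sigma\}}\big(\phi(r-y_r)+2\omega_r+\rho_r\big)\d r\bigg].
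\]
The expectation is at most $2\sigma+2\sigma^2+C\sigma^{21/20}$, by \eqref{eq:leak}, Lemma \ref{lem:variance} and Proposition \ref{prop:estimates}.$(i)$. Together with \eqref{eq:exit}, this yields
\[
\limsup_{N\to\infty}\P\Big[\min_{r\in[0,1]}S_r\le0\Big]\le\frac{1+4K}{K^2}\le\frac5K=\eps .
\]
This proves \eqref{eq:main}. The statement on $\Wc_1$ follows because $x\longmapsto x_4$ is $1$--Lipschitz-continuous.

\subsubsection{Step 5: the value functions}

On the event $\{S_1\ge0,\ \bar\tau=T\}$, Proposition \ref{prop:estimates}.$(iii)$ gives $\Psi(1-y_1)\le2\sigma$. Hence $y_1\ge1-o(1)$ there, uniformly. Elsewhere $y_1\ge-2$. Since $y_0=\E[y_1]$, Step 4 shows that
\begin{equation}\label{eq:label}
\liminf_{N\to\infty}y_0\ge1-3\eps\ge\frac34,\qquad\text{whereas}\qquad\lim_{N\to\infty}\Xi(0,S_0)=\Xi(0,\overline m_4)<\frac12 .
\end{equation}
Let $a_N\coloneqq P_0-(7,\Xi(0,S_0),\Xi(0,S_0)^2,0)$. This sequence is bounded, and $\liminf_N|a_N|\ge1/4$. By \eqref{eq:U} and \eqref{eq:d},
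\[
\frac1N\sum_{i=1}^N\big|u^{i,N}(0,\x^N)-U\big(0,x^{i,N},L^N(\x^N)\big)\big|\ge\frac1N\sum_{i=1}^N\big|a_N\cdot\widetilde X^i_0\big|-C\sigma .
\]
Along any subsequence on which $a_N$ converges to some $a$, the right-hand side tends to $\int|a\cdot(x-\overline m)|m(\d x)$. This is positive when $m$ is not supported by a hyperplane, since $a\ne0$. The proof of Theorem \ref{thm:main} is complete.\qed

\subsection{Proofs of the remaining results}

\begin{proof}[Proof of Theorem \ref{thm:perturb}]
Let $\Xi^\theta(t,\cdot)$ be the inverse of $y\longmapsto\Phi(t,y)+\theta y$. Put $\gamma^\theta\coloneqq\Xi^\theta(T,\cdot)$ and $g^\theta\coloneqq(5,\gamma^\theta,(\gamma^\theta)^2,0)$. The identity $\gamma^\theta(x)=\gamma(x-\theta\gamma^\theta(x))$ and $\gamma'\ge0$ show that $g^\theta$ has bounded derivatives, and converges to $g$ as stated. The proof of Theorem \ref{thm:main}.$(i)$ applies with $\Xi^\theta$ in place of $\Xi$. So does that of Lemma \ref{lem:influence}, which uses nothing about $\gamma$ beyond its regularity and its range.

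By \eqref{eq:R} and \eqref{eq:Phider}, $\Xi^\theta$ is smooth, with bounded first and second derivatives in space. The function $p\coloneqq(7-t,\Xi^\theta,(\Xi^\theta)^2,0)$ solves $\partial_tp+\psi(p)\partial_xp=-\be_1$ with $p(T,\cdot)=g^\theta$. By It\^o's formula,
\[
P_r-p(r,S_r)=\E_r\bigg[\int_r^T\Big(\big(b_s-\psi(p(s,S_s))\big)\partial_xp(s,S_s)+\frac{\sigma^2}2\partial_{xx}p(s,S_s)\Big)\d s\bigg].
\]
We have $|b_s-\psi(p(s,S_s))|\le C(|P_s-p(s,S_s)|+\overline{|\delta_s|})$. Gronwall's lemma and \eqref{eq:b} therefore give $\E[|P_r-p(r,S_r)|]\le C\sigma$ for all $r$. At $r=0$, this bounds the values, by \eqref{eq:U} and \eqref{eq:d}.

The mean-field control is $\nabla H(p(r,\hat x_r))$, where $\hat x$ solves $\dot{\hat x}_r=\psi(p(r,\hat x_r))$ and $\hat x_0=S_0$. A second use of Gronwall's lemma gives $\E[|S_r-\hat x_r|]\le C\sigma$. Since $\hat\alpha^i=\nabla H(P+\delta^i)$, the bound on the controls follows from \eqref{eq:b}. The finitely many values $N<N_o$ are covered by enlarging the constant.
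\end{proof}

Steps 3 and 4, the bound \eqref{eq:label}, and Section \ref{sec:estimates} use the game only through the conclusions of Lemma \ref{lem:reduced}, the bound $|S|\le\|\X\|$, and \eqref{eq:exit}. They do not require $\sigma^{-2}$ to be an integer. Both corollaries follow from this observation.

\begin{proof}[Proof of Corollary \ref{cor:pde}]
Take $w_T\coloneqq(\gamma,\gamma^2)$ and $a(t,w)\coloneqq\psi(7-t,w_1,w_2,0)$, multiplied by a smooth cut-off in $w$ which equals $1$ on $[-2,2]\times[0,4]$. By \eqref{eq:Phider}, the characteristics for $\sigma=0$ are the curves $\Phi(\cdot,y)$ with $y\in I$. Hence $w^0=(\Xi,\Xi^2)$.

For $\sigma>0$, the system has a bounded classical solution $w^\sigma$ with bounded gradient, see \cite{MPY}. Let $S$ solve $\d S_r=a(r,w^\sigma(r,S_r))\d r+\sigma\d B_r$ with $S_0=x$. Then $w^\sigma(\cdot,S)$ is a bounded martingale, so it equals $(y,y^2+v)$. The conclusions of Lemma \ref{lem:reduced} hold with $\rho^1=\rho^2=0$, and \eqref{eq:exit} holds with $|S|$ in place of $\|\X\|$. The claim follows from \eqref{eq:label}.
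\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:open}]
Let $\alpha$ be an open-loop Nash equilibrium, and define $S$, $y$, $v$ and $P$ as before. Replace $\alpha^i$ by $\alpha^i+h(\beta-\alpha^i)$, use the convexity of $L$, and let $h\downarrow0$. For every strategy $\beta$ this gives
\[
\E\bigg[\int_0^T\big((\beta_r-\alpha^i_r)\cdot(P_r+\delta^i_r)-L(\beta_r)+L(\alpha^i_r)\big)\d r\bigg]\le0,\qquad\delta^i_r\coloneqq\frac1N\Big(\E_r\big[\widetilde X^i_T\cdot g'(S_T)\big]\be_4-P_r\Big).
\]
Thus $\alpha^i=\nabla H(P+\delta^i)$, with $\overline{|\delta_r|}\le C\sigma^2(1+\|\X_r\|)$. The bounds \eqref{eq:a}--\eqref{eq:c} follow at once, and so does Lemma \ref{lem:reduced}. The proof of \eqref{eq:exit} is unchanged.
\end{proof}

\section{Estimates for the reduced forward--backward equation}\label{sec:estimates}

This section proves Proposition \ref{prop:estimates}. Convention \ref{conv} remains in force. At this stage, \eqref{eq:rho} only gives
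\begin{equation}\label{eq:rhocrude}
\E_\tau\bigg[\int_\tau^T\rho_r\d r\bigg]\le C\sigma,
\end{equation}
which is of the same order as the noise. We first use this bound to locate $S$ roughly. That improves the bound on $\rho$, which in turn lets us use a sharp barrier.

We write $\d y_r=\eta_r\cdot\d W_r$ and $\d B_r=\nu\cdot\d W_r$, where $W$ collects all the Brownian motions and $\nu$ is a unit vector. The martingale $y$ takes values in the open interval $I$. Since $|R|$ is convex, $S_T=\Phi^-(T,\xi)$ and $b$ is bounded, Jensen's inequality gives
\begin{equation}\label{eq:Rbound}
|R(y_r)|\le\E_r\big[|R(\xi)|\big]\le C+|S_r| .
\end{equation}

\subsection{A comparison lemma}

\begin{lemma}\label{lem:comparison}
Let $\Gamma:[0,T]\times I\longrightarrow\R$ be a $C^{1,2}$ function, and let $k$, $\lambda$, $a$ be positive numbers. All of them may depend on $N$. Assume that
\[
\partial_y\Gamma>0,\qquad|\Gamma|\le C+|R|,\qquad|\kappa|\le k\ \text{ where }\ \kappa\coloneqq\frac{\partial_{yy}\Gamma}{(\partial_y\Gamma)^2},\qquad2k\le\lambda\le\sigma^{-5/4}.
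\]
Assume also that $\lambda\E_\tau[\int_\tau^T\rho_r\d r]\le1/4$ at every stopping time. Put $\mathfrak e\coloneqq T(a+k^2\sigma^2/\lambda)+1/\lambda$. Then the following hold at every stopping time $\tau$.

$(i)$ If $\Gamma(T,\cdot)\le\Phi^-(T,\cdot)$ and $\partial_t\Gamma+\phi(t-y)+\frac{\sigma^2}2\kappa\ge-a$, then $S_\tau\ge\Gamma(\tau,y_\tau)-\mathfrak e$.

$(ii)$ If $\Gamma(T,\cdot)\ge\Phi^-(T,\cdot)$ and $\partial_t\Gamma+\phi(t-y)+2\omega(y-t,0)+\frac{\sigma^2}2\kappa\le a$, then $S_\tau\le\Gamma(\tau,y_\tau)+\mathfrak e$.
\end{lemma}

\begin{proof}
For $(i)$, let $D_r\coloneqq\Gamma(r,y_r)-S_r$. Its integrand against $W$ is $z\coloneqq\partial_y\Gamma\,\eta-\sigma\nu$. By \eqref{eq:drift}, its drift satisfies
\[
\partial_t\Gamma-b+\frac\kappa2|z+\sigma\nu|^2\ge-a-\rho-k\sigma|z|-\frac k2|z|^2\ge-a'-\rho-\frac\lambda2|z|^2,\qquad a'\coloneqq a+\frac{k^2\sigma^2}\lambda .
\]
Therefore
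\[
\exp\bigg(\lambda D_r+\lambda a'(r-\tau)+\lambda\int_\tau^r\rho_s\d s\bigg),\qquad r\in[\tau,\bar\tau],
\]
is a local sub-martingale. By \eqref{eq:Rbound}, $|D|\le C$ on $[\tau,\bar\tau]$. Khas'minskii's lemma states that if $\E_{\tau'}[\int_{\tau'}^{\bar\tau}f_s\d s]\le1/2$ for a non-negative process $f$ and all stopping times $\tau'\in[\tau,\bar\tau]$, then $\E_\tau[\exp(\int_\tau^{\bar\tau}f_s\d s)]\le2$. It applies here to $f=2\lambda\rho$. In particular the process above is a true sub-martingale, and the Cauchy--Schwarz inequality gives
\[
\e^{\lambda D_\tau}\le\sqrt2\,\e^{\lambda a'T}\,\E_\tau\big[\e^{2\lambda D_{\bar\tau}}\big]^{1/2}.
\]
On $\{\bar\tau=T\}$ we have $D_{\bar\tau}\le0$. By \eqref{eq:exit}, the last expectation is thus at most $1+\exp(C\sigma^{-5/4}-\sigma^{-4/3}/4)$, which is less than $2$ for $N$ large. Hence $D_\tau\le a'T+(\log2)/\lambda\le\mathfrak e$.

For $(ii)$, apply the same argument to $-D$. The lower bound in \eqref{eq:drift} and $\omega_r\le\omega(y_r-r,0)$ give the same inequality for its drift.
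\end{proof}

\subsection{Improving the error bound}

\begin{lemma}\label{lem:crude}
At every stopping time $\tau$, if $y_\tau\le\tau$, then $|S_\tau-\Phi^-(\tau,y_\tau)|\le C\sigma^{1/3}$.
\end{lemma}

\begin{proof}
We apply parts $(i)$ and $(ii)$ of Lemma \ref{lem:comparison} to the respective functions
\[
\Phi^-(t,y)+\sigma^{1/3}(y-2),\qquad\Phi^-(t,y)+2\Omega(y-t)+\sigma^{1/3}(y+2).
\]
Both have $\partial_y\Gamma\ge\sigma^{1/3}(1+R')$. By \eqref{eq:R}, we can take $k=C\sigma^{-2/3}$. In both differential inequalities, all the terms on the left cancel except $\sigma^2\kappa/2$, so we can take $a=k\sigma^2$. The choice $\lambda=\sigma^{-5/6}$ is allowed by \eqref{eq:rhocrude}, and gives $\mathfrak e\le C\sigma^{5/6}$. The claim follows because $\Omega(y-t)=0$ for $y\le t$.
\end{proof}

Let $s_\sigma\coloneqq8/\log(1/\sigma)$, so that $\phi(s_\sigma)=\sigma^{1/8}$ and $\phi(2s_\sigma)=\sigma^{1/16}$. The next lemma says that little uncertainty remains once the population has left the origin.

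\begin{lemma}\label{lem:departed}
At every stopping time $\tau$, if $\tau-y_\tau\ge2s_\sigma$, then $v_\tau\le C\sigma^{1/3}$.
\end{lemma}

\begin{proof}
Let $\tau'\coloneqq\bar\tau\wedge\inf\{r\ge\tau:y_r\ge y_\tau+s_\sigma\}$ and $\Delta_r\coloneqq S_r-\Phi^-(r,y_r)$. It\^o's formula gives
\begin{equation}\label{eq:Delta}
\d\Delta_r=\Big(b_r+\phi(r-y_r)-\frac12\partial_{yy}\Phi^-|\eta_r|^2\Big)\d r+\big(\sigma\nu-\partial_y\Phi^-\eta_r\big)\cdot\d W_r .
\end{equation}
On $[\tau,\tau']$ we have $r-y_r\ge s_\sigma$. Hence $\omega_r=0$ and $|b_r+\phi(r-y_r)|\le\rho_r$. Also $|\Delta_r|\le C\sigma^{1/3}$ by Lemma \ref{lem:crude}. Finally $\partial_y\Phi^-\ge\sigma^{1/8}(1+R')$, so that $|\partial_{yy}\Phi^-|\le C\sigma^{-1/4}(\partial_y\Phi^-)^2$ by \eqref{eq:R}. For $N$ large, the drift of $\Delta^2$ on this interval is therefore at least
\[
\Big(\frac12-C\sigma^{1/12}\Big)(\partial_y\Phi^-)^2|\eta|^2-\sigma^2-C\rho\ge\frac14\sigma^{1/4}|\eta|^2-\sigma^2-C\rho .
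\]
After localisation, the bound $\Delta^2\le C\sigma^{2/3}$ and \eqref{eq:rhocrude} give
\[
\E_\tau\big[(y_{\tau'}-y_\tau)^2\big]=\E_\tau\bigg[\int_\tau^{\tau'}|\eta_r|^2\d r\bigg]\le C\sigma^{5/12}.
\]
By Chebyshev's inequality and \eqref{eq:exit}, $\P_\tau[\tau'<T]\le C\sigma^{5/12}s_\sigma^{-2}$. Since $y_{\tau'}=\xi$ on $\{\tau'=T\}$, we conclude that
\[
v_\tau\le\E_\tau\big[(y_{\tau'}-y_\tau)^2\big]+16\,\P_\tau[\tau'<T]\le C\sigma^{1/3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:estimates}.$(i)$]
By \eqref{eq:rho}, only the term $\phi'(r-y_r)\rho^1_r$ needs attention. Let $\tau'\coloneqq T\wedge\inf\{r\ge\tau:r-y_r\ge2s_\sigma\}$.

Before $\tau'$, \eqref{eq:flat} with $a=4/5$ gives $\phi'(r-y_r)\le C\sigma^{1/20}$. By \eqref{eq:rho}, this interval contributes at most $C\sigma^{21/20}$.

On $\{\tau'<T,\ \tau'\le\bar\tau\}$, we apply \eqref{eq:rho} and Lemma \ref{lem:departed} at $\tau'$. The interval $[\tau',T]$ then contributes at most $C(\sigma^{7/6}+\sigma^{11/10})$.

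On $\{\bar\tau<\tau'\}$ we use $\rho^1\le C+\rho^2$. The contribution of this event is at most $C\P_\tau[\bar\tau<T]+C\sigma^{6/5}$.
\end{proof}

\subsection{A travelling wave barrier}

Let $d:[-2,4]\longrightarrow(0,\infty)$ solve
\begin{equation}\label{eq:wave}
d'(s)=\frac{\sigma^2}{2d(s)}-\phi(s),\qquad d(-2)=\sigma .
\end{equation}
The right-hand side is positive when $d<\sigma^2/2$, and $(d^2)'\le\sigma^2$. The solution therefore exists on the whole interval, with $d(s)\le\sigma\sqrt{3+s}$. Put $\Pi\coloneqq\sigma^2/(2d)>0$ and $q\coloneqq-d'=\phi-\Pi$. Then
\begin{equation}\label{eq:q}
\Pi'=\frac{2\Pi^2}{\sigma^2}q,\qquad q'=\phi'-\frac{2\Pi^2}{\sigma^2}q .
\end{equation}

\begin{lemma}\label{lem:wave}
We have $-\sigma/2\le q\le C\sigma^{0.99}$ on $[-2,4]$.
\end{lemma}

\begin{proof}
We have $q(-2)=-\sigma/2$, and $q'>0$ wherever $q<0$. This gives the lower bound. Since $\int_{-2}^4q(s)\d s\le d(-2)=\sigma$, it also gives $\int_{-2}^4q^+(s)\d s\le4\sigma$.

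Suppose that $q$ has a positive maximum $q_\star$, attained at $s_\star$. Then $s_\star>-2$ and $q'(s_\star)\ge0$. We use \eqref{eq:flat} with $a=0.99$ and distinguish two cases.

If $\phi(s_\star)\ge2q_\star$, then $\Pi(s_\star)\ge\phi(s_\star)/2$. By \eqref{eq:q},
\[
q_\star\le\frac{\sigma^2\phi'(s_\star)}{2\Pi(s_\star)^2}\le C\sigma^2\phi(s_\star)^{-1.01}\le C\sigma^2q_\star^{-1.01}.
\]
Thus $q_\star\le C\sigma^{2/2.01}$.

If $\phi(s_\star)<2q_\star$, then $q'\le\phi'\le Cq_\star^{0.99}$ at all points of $[-2,s_\star]$ where $q\ge0$, because $\phi$ is non-decreasing. Since $q(-2)<0$, it follows that $q\ge q_\star/2$ on an interval of length at least $q_\star^{0.01}/(2C)$. Hence $q_\star^{1.01}\le C\int_{-2}^4q^+(s)\d s\le C\sigma$.

In both cases $q_\star\le C\sigma^{0.99}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:estimates}.$(ii)$]
Let $R_-\coloneqq\min(R,0)$, which is smooth and vanishes on $[-1,2)$. We apply Lemma \ref{lem:comparison}.$(i)$ to
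\[
\Gamma(t,y)\coloneqq R_-(y)-\Psi(t-y)-d(t-y)\le\Phi^-(t,y).
\]
With $\Pi$ and $q$ evaluated at $t-y$, we have
\[
\partial_t\Gamma=-\Pi,\qquad\partial_y\Gamma=\Pi+R_-'>0,\qquad\kappa=-\frac{2q}{\sigma^2}\frac{\Pi^2}{(\Pi+R_-')^2}+\frac{R_-''}{(\Pi+R_-')^2}.
\]
Where $R_-''\ne0$ we have $t-y\ge1$, and so $\Pi\ge\phi(1)/2$ for $N$ large, by Lemma \ref{lem:wave}. The last term in $\kappa$ is therefore bounded, by \eqref{eq:R}. It follows that $|\kappa|\le k\coloneqq C\sigma^{-1.01}$, and that for $N$ large
\[
\partial_t\Gamma+\phi(t-y)+\frac{\sigma^2}2\kappa\ge q\bigg(1-\frac{\Pi^2}{(\Pi+R_-')^2}\bigg)-C\sigma^2\ge-\frac\sigma2-C\sigma^2\ge-\sigma .
\]
We take $a=\sigma$ and $\lambda=\sigma^{-1.04}$. This is allowed by Proposition \ref{prop:estimates}.$(i)$, and gives $\mathfrak e\le2\sigma+C\sigma^{1.02}$. If $y\ge t$, then $\Gamma(t,y)=-d(t-y)\ge-\sqrt3\,\sigma$. Since $2+\sqrt3<4$, the claim follows.
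\end{proof}

\subsection{The bound on the positive half-line}

\begin{proof}[Proof of Proposition \ref{prop:estimates}.$(iii)$]
We work on the event where $\tau\le1$, $S_\tau\ge0$ and $y_\tau<\tau$, since there is nothing to prove if $y_\tau\ge\tau$. Let
\[
\tau'\coloneqq T\wedge\inf\{r\ge\tau:y_r\ge r\wedge1\}.
\]
On $[\tau,\tau']$ we have $\omega_r=0$ and $y_r\le1$. The function $\Phi^-(r,\cdot)$ is concave on $(-2,1]$. By \eqref{eq:drift} and \eqref{eq:Delta}, the process $\Delta_r+\int_\tau^r\rho_s\d s$ is thus a local sub-martingale on this interval. It is a true sub-martingale by \eqref{eq:Rbound}. We claim that
\begin{equation}\label{eq:claim}
\Delta_{\tau'}\le S_\tau+\sigma|B_{\tau'}-B_\tau|+\int_\tau^T\rho_r\d r .
\end{equation}
If $\tau'=T$, this holds because $\Delta_T=0$ and $S_\tau\ge0$. Otherwise $y_{\tau'}=\tau'\wedge1$, and so $\Delta_{\tau'}=S_{\tau'}+\Psi(\tau'-1)$. On $[\tau,\tau']$ we have $b_r\le-\phi(r-1)+\rho_r$. Moreover $\int_\tau^{\tau'}\phi(r-1)\d r=\Psi(\tau'-1)$, because $\tau\le1$. This proves \eqref{eq:claim}.

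Since $R(y_\tau)\le0$, we have $\Delta_\tau\ge S_\tau+\Psi(\tau-y_\tau)$. The sub-martingale inequality, \eqref{eq:claim} and Proposition \ref{prop:estimates}.$(i)$ now give
\[
\Psi(\tau-y_\tau)\le\sigma\sqrt T+2\,\E_\tau\bigg[\int_\tau^T\rho_r\d r\bigg]\le\sqrt2\,\sigma+C\sigma^{21/20}\le2\sigma,
\]
for $N$ large.
\end{proof}

\end{document}
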